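\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,esint}
\allowdisplaybreaks[4]
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\let\ve=\varepsilon
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}^2}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\res}{\,\llcorner\,}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

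\begin{document}
\title[Nematic droplets from the Landau-de Gennes energy]
{The nematic droplet problem as an asymptotic limit of the Landau-de Gennes energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the three-dimensional Landau-de Gennes energy at the temperature where the isotropic and nematic phases coexist. Its surface tension and its Frank constants are all of the same order exactly when $L_1+\frac23L_2$ is of order $\ve^2$. We prove that in this regime sequences of bounded energy are strongly compact, and that the energy $\Gamma$-converges to a liquid crystal droplet functional: the area of a free interface plus the Oseen-Frank energy of the region it encloses, with strong homeotropic anchoring. No uniaxiality or minimality is assumed, and no regularity of the limit.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Background of the nematic droplet problem}

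A drop of nematic liquid crystal in an isotropic liquid is classically described by a set $\Omega\subset\R^3$ and a director $n:\Omega\to\Sp$, with the energy
\begin{align}\label{droplet}
 \sigma\,\cH(\partial\Omega)+\int_\Omega W(n,\nabla n)\ud x.
\end{align}
Here $\sigma$ is the surface tension and
\begin{align}\label{OF}
\begin{split}
 W={}&k_1(\dv n)^2+k_2(n\cdot\curl n)^2+k_3|n\times\curl n|^2\\
 &+(k_2+k_4)\big(\tr(\nabla n)^2-(\dv n)^2\big)
\end{split}
\end{align}
is the Oseen-Frank density. An anchoring condition ties $n$ to the normal $\nu$ of $\partial\Omega$; the homeotropic one is $n=\pm\nu$. Both $\Omega$ and $n$ are unknown, and the two terms in \eqref{droplet} compete. We refer to Virga \cite{Vir}, Lin-Poon \cite{LP} and Geng-Lin \cite{GL} for the analysis of such problems. In these models the sharp interface, its tension and the anchoring are postulated.

The Landau-de Gennes theory describes both phases by one field with values in the space $\cQ$ of symmetric trace-free $3\times3$ matrices. Its energy is
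\begin{align}\label{LdG}
 \cF_\ve(Q)=\int\Big\{\frac{L_1}2|\nabla Q|^2+\frac{L_2}2|\nabla\cdot Q|^2+\frac1{\ve^2}F_b(Q)\Big\}\ud x.
\end{align}
At the coexistence temperature, after rescaling $Q$ and $\ve$, the usual quartic bulk energy reads
\begin{align*}
 F_b(Q)=\frac12|Q|^2-3\tr Q^3+\frac34|Q|^4 .
\end{align*}
It is nonnegative, and its zero set is
\begin{align*}
 \cK=\cN\cup\{0\},\qquad \cN=\Big\{n\otimes n-\frac13I:\ n\in\Sp\Big\}.
\end{align*}
The well $\cN$ is the nematic phase and $0$ is the isotropic phase. It is natural to ask whether \eqref{droplet} can be derived from \eqref{LdG}.

The flat isotropic-nematic interface was studied formally by de Gennes \cite{dG}, and rigorously by Park-Wang-Zhang-Zhang \cite{PWZZ}. In higher dimensions, Lin-Pan-Wang \cite{LPW} obtained a two-term expansion of the minimal energy for potentials with manifold wells. Lin-Wang \cite{LW} did so for Ericksen's model and derived the anchoring conditions. For \eqref{LdG} with a fixed $L_2\in(-\frac32L_1,0)$ and suitably prepared boundary data, Lin-Wang-Zhang \cite{LWZ} showed that the surface tension is proportional to $\ve^{-1}\sqrt{L_1+2L_2/3}$, and that the next term is an Oseen-Frank energy with homeotropic anchoring. In all these expansions the area is of order $\ve^{-1}$ and the elastic energy is of order one. The interface is therefore determined by area minimization alone, and the director has no effect on it.

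Two ways of restoring the competition have been studied. One is to add a phase field and an anchoring term to \eqref{LdG}; see Wu et al.\ \cite{Wu}, and Guan-Wang-Zhang \cite{GWZ}, who identify the limit on droplets with $C^2$ boundary. The other is to take elastic constants of very different sizes. Golovaty-Novack-Sternberg-Venkatraman \cite{GNSV} did this for a planar vector model. They proved compactness, and energy bounds under an additional $BV$ assumption, and they conjectured the $\Gamma$-limit. We know of no earlier derivation of a functional \eqref{droplet} from the energy \eqref{LdG} itself. This paper gives one.

\subsection{Presentation of the main results}

Let $M$ be $\R^3$ or the torus $\mathbb T^3=\R^3/\mathbb Z^3$, and consider \eqref{LdG} on $H^1(M;\cQ)$. We fix the twist constant $L_1>0$, which amounts to choosing the unit of energy. We let $L_2=L_2(\ve)$ vary in the range $L_2\ge-\frac32L_1$ where the elastic energy is nonnegative, and we set
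\begin{align*}
 \beta_\ve=\sqrt{L_1+\tfrac23L_2},\qquad \gamma_\ve=\frac{\beta_\ve}{\ve}.
\end{align*}
Following \cite{LWZ}, we introduce the symmetric curl
\begin{align*}
 \cT(Q)_{ij}=\epsilon^{ikl}\partial_kQ_{lj}+\epsilon^{jkl}\partial_kQ_{li}.
\end{align*}
Write $D_hf=f(\cdot+h)-f$. The space of limit configurations is
\begin{align*}
 \cX=\Big\{Q\in L^2(M;\cK):\ \cT(Q)\in L^2(M),\ \ [Q]^2:=\sup_{h\ne0}\frac{\|D_hQ\|_{L^2}^2}{|h|}<\infty\Big\},
\end{align*}
where $\cT(Q)$ is taken in the sense of distributions on all of $M$. For $Q\in\cX$ we call $\Omega=\{Q\ne0\}$ the nematic set and denote its indicator by $\chi$. On $\Omega$ we write $Q=n\otimes n-\frac13I$; the sign of $n$ never matters. Since $|D_h\chi|\le\frac32|D_hQ|^2$, the set $\Omega$ has finite perimeter. We denote its reduced boundary by $\partial^*\Omega$ and its inner normal by $\nu$. Given $\gamma>0$, define
\begin{align*}
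 \cF_0(Q)=\frac\gamma9\,\cH(\partial^*\Omega)+\frac{L_1}8\int_M|\cT(Q)|^2\ud x\qquad\text{for }Q\in\cX,
\end{align*}
and $\cF_0=+\infty$ outside $\cX$.

\begin{theorem}\label{thm:1}
Assume that $\gamma_\ve\to\gamma\in(0,\infty)$ as $\ve\to0$.
\begin{itemize}
\item[(i)] If $\cF_\ve(Q_\ve)$ is bounded, a subsequence of $Q_\ve$ converges strongly in $L^2_{loc}(M)$ to an element of $\cX$.
\item[(ii)] If $Q_\ve\to Q$ in $L^2_{loc}(M)$, then $\liminf\cF_\ve(Q_\ve)\ge\cF_0(Q)$.
\item[(iii)] For every $Q\in\cX$ there are $Q_\ve\to Q$ in $L^2(M)$ with $\cF_\ve(Q_\ve)\to\cF_0(Q)$.
\end{itemize}
\end{theorem}

The second result shows that $\cF_0$ is the droplet energy \eqref{droplet} with homeotropic anchoring, on the whole of $\cX$.

\begin{theorem}\label{thm:2}
Let $Q\in\cX$.
\begin{itemize}
\item[(i)] \emph{(Anchoring.)} For $\cH$-a.e.\ $x\in\partial^*\Omega$, as $r\to0$,
\begin{align*}
 Q(x+rz)\to \chi_{\{z\cdot\nu(x)>0\}}\Big(\nu(x)\otimes\nu(x)-\frac13I\Big)\quad\text{in }L^1_{loc}(\R^3).
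\end{align*}
\item[(ii)] \emph{(Absence of walls.)} It holds that
\begin{align*}
 \lim_{r\to0}\frac1{r^4}\int_\Omega\int_{\Omega\cap B_r(x)}|Q(x)-Q(y)|^2\ud y\ud x=0 .
\end{align*}
\item[(iii)] \emph{(Elastic energy.)} $Q$ is approximately differentiable a.e., and
\begin{align*}
 \cF_0(Q)=\frac\gamma9\,\cH(\partial^*\Omega)+\int_\Omega W(n,\nabla n)\ud x,
\end{align*}
where $W$ is given by \eqref{OF} with
\begin{align}\label{constants}
 k_1=k_3=\frac{L_1}4,\qquad k_2=L_1,\qquad k_2+k_4=\frac{L_1}2 .
\end{align}
Moreover $Q\in H^1_{loc}(U)$ for every open $U$ with $|U\setminus\Omega|=0$.
\end{itemize}
A $\cK$-valued field whose nematic set $\Omega$ is bounded, open and smooth belongs to $\cX$ if and only if $Q\in H^1(\Omega;\cN)$ and $n=\pm\nu$ on $\partial\Omega$.
\end{theorem}

No other scaling leads to \eqref{droplet} with finite positive constants.

\begin{proposition}\label{prop:other}
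If $\gamma_\ve\to\infty$ and $\cF_\ve(Q_\ve)$ is bounded, then a subsequence of $|Q_\ve|$ converges in $L^2_{loc}$ to a constant, so there is no interface. If $\gamma_\ve\to0$, there are $Q_\ve$ with $\cF_\ve(Q_\ve)\to0$ which have no subsequence converging strongly in $L^2_{loc}$.
\end{proposition}

Thus \eqref{constants} with homeotropic anchoring is the only droplet model of this kind contained in \eqref{LdG}. In particular, tangentially anchored drops do not arise in this way.

Theorem \ref{thm:1} allows a volume constraint, an external field and a cholesteric term. For $q\in\R$ and a matrix field $B\in L^2(\mathbb T^3)$, put
\begin{align*}
 \mathcal G(Q)=\int_{\mathbb T^3}\big(q\,Q:\cT(Q)-B:Q\big)\ud x .
\end{align*}
For $\cN$-valued fields one has $Q:\cT(Q)=2\,n\cdot\curl n$.

\begin{corollary}\label{cor}
Let $M=\mathbb T^3$, $\gamma_\ve\to\gamma\in(0,\infty)$ and $0<m<1$. Then $\cF_0+\mathcal G$ attains its minimum under the constraint $|\Omega|=m$. Minimizers of $\cF_\ve+\mathcal G$ under the constraint $\frac32\int|Q|^2=m$ converge in $L^2$, along subsequences, to minimizers of this problem, and the minimal values converge.
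\end{corollary}

\begin{remark}\label{rem:assemblage}
The condition $[Q]<\infty$ cannot be replaced by finiteness of the perimeter. Let
\begin{align*}
 H_a(x)=\frac{(x-a)\otimes(x-a)}{|x-a|^2}-\frac13I
\end{align*}
be the hedgehog centered at $a$. Then $\cT(\chi_{B_r(a)}H_a)=0$. Fill a cube, up to a null set, with disjoint balls, each carrying its own hedgehog, as in the sphere assemblage of polycrystal theory \cite{Sch}. The resulting field has $\cT(Q)=0$ and its nematic set is the cube. By Sections 2.4 and 3.2 it is not in $\cX$. Hence no constraint on $\cT(Q)$ and on the perimeter alone can give compactness.
\end{remark}

Let us describe the difficulties that do not occur in \cite{LPW,LW,LWZ}. By the div-curl decomposition of \cite{LWZ}, which is our starting point,
\begin{align}\label{split}
 \cF_\ve(Q)=\gamma_\ve\int_M\Big\{\frac\delta2|\nabla Q|^2+\frac1\delta F_b(Q)\Big\}\ud x-\frac{L_2}{12}\int_M|\cT(Q)|^2\ud x,\qquad \delta=\beta_\ve\ve .
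\end{align}
First, the coefficient of $|\nabla Q|^2$ now tends to zero and $\cT$ is not elliptic. There is no $SBV$ bound, and a wall inside the nematic phase would cost only a finite amount of energy. One has to exclude both the microstructure of Remark \ref{rem:assemblage} and walls, including unrectifiable ones. Second, the limit interface is an arbitrary reduced boundary. We do not know whether an element of $\cX$ is in $BV$, or whether it can be approximated by smooth anchored droplets.

The proof has three ingredients. The first is a family of entropies for $\cT$. Seven pairs of them, built from cubic harmonic polynomials, have a div-curl pairing that controls $|Q-Q'|^2$ (Lemma \ref{lem:pair}). This gives compactness and the bound on $[Q]$. Because the control is quadratic, it also forces the singular part of the entropy production onto a set of finite area. The second is a family of singular entropies, each of which is a conservation law along parallel lines. With the Besicovitch-Federer projection theorem, they remove the unrectifiable part of that set. The third is that the div-curl estimate comes from an identity, in which $\partial^*\Omega$ accounts for the whole leading term. This gives Theorem \ref{thm:2}(ii), and then a mollification of $Q$ is a recovery sequence.

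Several ideas come from the theory of the Aviles-Giga energy. Entropies and their use for compactness are due to \cite{JK,ADM,DKMO}, Besov estimates by compensation to \cite{GP,GhL}, the blow-up analysis of entropy solutions to \cite{DO}, and recovery by mollification, for $BV$ limits, to \cite{CD,Pol}. Lemma \ref{lem:rigid} is analogous to a theorem of Bochard-Ignat \cite{BI}. For the planar eikonal equation, concentration of the entropy production is the subject of the recent preprint \cite{Eik}, which we do not use. The combination of slicing with the projection theorem comes from the theory of functions of bounded deformation, where it goes back to Kohn; see \cite{ACD}.

We do not treat Dirichlet data or the regularity of optimal droplets. Section 2 constructs the entropies. Section 3 proves Theorem \ref{thm:2}, with one step left to the Appendix. Section 4 proves Theorem \ref{thm:1}, Corollary \ref{cor} and Proposition \ref{prop:other}.

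\section{Preliminary}

Functions on $\mathbb T^3$ are regarded as periodic functions on $\R^3$, and all radii are small. We use the standard density, rectifiability and slicing theorems from \cite[Chapters 2 and 3]{AFP}.

\subsection{The bulk energy and the operator $\cT$}

Let $s=\sqrt{3/2}\,|Q|$, and let $\vartheta\in[0,\pi/3]$ be the angle between $Q$ and a nearest point of $\cN$. Diagonalizing $Q$ gives $\tr Q^3=\frac29s^3\cos3\vartheta$, and so
\begin{align}\label{Fpolar}
 F_b(Q)=\mathfrak f(s)+\frac23s^3(1-\cos3\vartheta),\qquad \mathfrak f(s)=\frac13s^2(1-s)^2 .
\end{align}
Since $\dist(Q,\cN)^2=\frac23\big((1-s)^2+2s(1-\cos\vartheta)\big)$, it follows that
\begin{align}\label{Fdist}
 F_b(Q)\ge\frac34|Q|^2\dist(Q,\cN)^2\ge\frac18\dist(Q,\cK)^2 .
\end{align}
Also $F_b(Q)=\frac12\big|Q-3Q^2+|Q|^2I\big|^2$, so $\sqrt{F_b}$ is locally Lipschitz.

The decomposition \cite[Lemma 2.3]{LWZ} is the pointwise identity
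\begin{align}\label{decomp}
 |\nabla Q|^2=\frac32|\nabla\cdot Q|^2+\frac14|\cT(Q)|^2+\big(\partial_kQ_{li}\partial_lQ_{ki}-|\nabla\cdot Q|^2\big).
\end{align}
The last term integrates to zero on $M$, which gives \eqref{split}.

For $G=(G_1,G_2,G_3)\in\cQ^3$, let $\cT[G]\in\cQ$ be obtained from $\cT(Q)$ by replacing $\partial_kQ$ with $G_k$. For $Z\in\cQ$ and $\xi\in\R^3$ write $Z\otimes\xi=(\xi_kZ)_k$. By \eqref{decomp},
\begin{align*}
 |\cT[Z\otimes e_3]|^2=2(Z_{11}-Z_{22})^2+8Z_{12}^2+2Z_{13}^2+2Z_{23}^2 .
\end{align*}
By rotation invariance we get, for $\xi\in\Sp$,
\begin{align}\label{jump}
 \cT[Z\otimes\xi]=0\quad\Longleftrightarrow\quad Z\in\R\Big(\xi\otimes\xi-\frac13I\Big).
\end{align}
We call $G$ \emph{tangent} at $n\otimes n-\frac13I$ if $G_k=n\otimes p_k+p_k\otimes n$ with $p_k\perp n$. Here $p_k$ stands for $\partial_kn$. For tangent $G$, \eqref{decomp} gives
\begin{align}\label{TOF}
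 \frac{L_1}8|\cT[G]|^2=W(n,\nabla n)
\end{align}
with the constants \eqref{constants}. If $n=e_3$ and $p_k=(p_{k1},p_{k2},0)$, this reads
\begin{align}\label{Ttan}
 |\cT[G]|^2=2(p_{11}-p_{22})^2+2(p_{12}+p_{21})^2+6(p_{12}-p_{21})^2+2|p_3|^2 .
\end{align}
So on the six-dimensional space of tangent $G$, the kernel of $\cT$ is spanned by the pure splay $p_k=e_k-n_kn$, and $\cT$ maps this space onto $\cQ$. In particular $\cT(H_a)=0$.

\subsection{Entropies}

An \emph{entropy} is a smooth, even, $0$-homogeneous, divergence-free vector field $\Phi$ on $\R^3\setminus\{0\}$. We regard any even function $\Phi$ on $\Sp$ as a function on $\cK$, by setting $\Phi(n\otimes n-\frac13I)=\Phi(n)$ and $\Phi(0)=0$. For example, the constant entropies give $\Phi(Q)=\chi e_j$.

\begin{lemma}\label{lem:chain}
Every entropy has an extension $\Phi\in C_c^\infty(\{|Q|>\frac12\};\R^3)$, and there is $A_\Phi\in C_c^\infty(\{|Q|>\frac12\};\cQ)$, such that for all $Q\in H^1_{loc}$
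\begin{align}\label{chain}
 \big|\dv\Phi(Q)-A_\Phi(Q):\cT(Q)\big|\le C_\Phi\dist(Q,\cK)\,|\nabla Q| .
\end{align}
At $P=n\otimes n-\frac13I$, the matrix $A_\Phi(P)$ is determined by
\begin{align}\label{defA}
 A_\Phi(P):\cT[G]=\sum_k p_k\cdot\nabla\Phi_k(n)\quad\text{for all tangent }G,
\end{align}
and $|A_\Phi(P)|\le C|\nabla\Phi(n)|$.
\end{lemma}

\begin{proof}
For the pure splay, the right side of \eqref{defA} equals $\dv\Phi(n)=0$. Thus \eqref{defA} defines a smooth map $A_\Phi$ on $\cN$ with the stated bound. For $P\in\cN$ and small $N$ normal to $\cN$ at $P$, set
\begin{align*}
 \Phi_k(P+N)=\Phi_k(P)+A_\Phi(P):\cT[N\otimes e_k],\qquad A_\Phi(P+N)=A_\Phi(P),
\end{align*}
and cut off both maps away from $\cN$. The linear form
\begin{align*}
 \cQ^3\ni G\mapsto\sum_kD\Phi_k(Q)G_k-A_\Phi(Q):\cT[G]
\end{align*}
is Lipschitz in $Q$. It vanishes for $Q=0$. For $Q\in\cN$ it vanishes on tangent $G$ by \eqref{defA} and on normal $G$ by construction. This proves \eqref{chain}.
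\end{proof}

By the addition theorem for spherical harmonics, there is a basis $Y_1,\dots,Y_7$ of the homogeneous harmonic cubics with
\begin{align*}
 Z(x,y):=\sum_iY_i(x)Y_i(y)=5(x\cdot y)^3-3(x\cdot y)|x|^2|y|^2 .
\end{align*}
Define even $0$-homogeneous fields by their values on $\Sp$:
\begin{align*}
 \Phi^i(n)=\nabla Y_i(n)+3Y_i(n)n,\qquad V^i(n)=\nabla Y_i(n)-2Y_i(n)n .
\end{align*}

\begin{lemma}\label{lem:pair}
The fields $\Phi^i$ and $V^i\times e_j$ are entropies. For $P,P'\in\cK$ let
\begin{align*}
 \Lambda(P,P')=\sum_i\big(\Phi^i(P)-\Phi^i(P')\big)\cdot\big(V^i(P)-V^i(P')\big).
\end{align*}
Then $\Lambda(P,P')\ge30|P-P'|^2$, and $\Lambda(P,0)=36$ for $P\in\cN$.
\end{lemma}

\begin{proof}
On $\Sp$ we have $\dv(|z|^{-2}\nabla Y_i)=-6Y_i$ and $\dv(|z|^{-4}Y_iz)=2Y_i$, so $\dv\Phi^i=0$. Also $V^i=\nabla(|z|^{-2}Y_i)$, so $\dv(V^i\times e_j)=e_j\cdot\curl V^i=0$.

Let $t=n\cdot n'$. At $(x,y)=(n,n')$ one computes
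\begin{align*}
 \nabla_x\cdot\nabla_yZ=63t^2-21,\qquad n'\cdot\nabla_xZ=n\cdot\nabla_yZ=9t^2-3 .
\end{align*}
Therefore
\begin{align*}
 \sum_i\Phi^i(n)\cdot V^i(n')&=(63t^2-21)+(3-2)(9t^2-3)-6t(5t^3-3t)\\
 &=36-30(1-t^2)(2-t^2).
\end{align*}
For $P,P'\in\cN$ this gives $\Lambda(P,P')=60(1-t^2)(2-t^2)$, while $|P-P'|^2=2(1-t^2)$. It also gives $\Lambda(P,0)=36$, while $|P|^2=\frac23$.
\end{proof}

We denote by $\mathcal E$ the finite family of the entropies $\Phi^i$ and $V^i\times e_j$. For a $\cK$-valued field $Q$, the distributions $\dv(V^i\times e_j)(Q)$ are the components of $\curl V^i(Q)$.

We also need singular entropies. For $e\in\Sp$ let
\begin{align*}
 \bg_e(z)=\frac{(e\times z)\otimes(e\times z)}{|e\times z|^2}\quad(z\notin\R e),\qquad \bg_e=0\text{ on }\R e .
\end{align*}
This matrix records the plane spanned by $e$ and $z$.

\begin{lemma}\label{lem:sing}
Let $g$ be an entry of $\bg_e$. For $0<\tau<\frac12$ there is an entropy $\Psi^\tau$ such that, on $\Sp$,
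\begin{gather*}
 \Psi^\tau=ge\ \text{ if }|e\times n|\ge2\tau,\qquad \Psi^\tau=0\ \text{ if }|e\times n|\le\tau,\\
 |\Psi^\tau|\le C,\qquad|\nabla\Psi^\tau|\le\frac C{|e\times n|}.
\end{gather*}
In particular $\dv\Psi^\tau(Q)\to\partial_e[g(Q)]$ in distributions as $\tau\to0$, for every measurable $\cK$-valued $Q$.
\end{lemma}

\begin{proof}
Let $\zeta$ be smooth, with $\zeta=0$ on $(-\infty,1]$ and $\zeta=1$ on $[2,\infty)$. Put $t=|e\times z|/(\tau|z|)$ and $f=\zeta(t)g$. Since $\partial_eg=0$,
\begin{align*}
 \Psi^\tau:=fe-\frac12(\partial_ef)z=g\Big(\zeta(t)e+\frac12t\zeta'(t)\frac{(z\cdot e)z}{|z|^2}\Big).
\end{align*}
The first expression is divergence-free because $\partial_ef$ is $(-1)$-homogeneous. The other properties are read off from the second.
\end{proof}

\subsection{Two div-curl estimates}

\begin{lemma}\label{lem:compact}
Let $U$ be open, $P_j:U\to\cQ$, and $\dist(P_j,\cK)\to0$ in $L^2_{loc}(U)$. If $\dv\Phi(P_j)$ is locally bounded in the space of measures for each $\Phi\in\mathcal E$, then $P_j$ is precompact in $L^2_{loc}(U)$.
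\end{lemma}

\begin{proof}
Since $\Phi(P_j)$ is bounded, Murat's lemma shows that $\dv\Phi(P_j)$ is precompact in $H^{-1}_{loc}$. This remains true if $P_j$ is replaced by a measurable nearest point in $\cK$, so we may assume that $P_j$ is $\cK$-valued. Let $(\pi_x)$ be the Young measure of a subsequence. The div-curl lemma \cite{Tar}, applied to $\Phi^i(P_j)$ and $V^i(P_j)$, gives $\iint\Lambda\ud\pi_x\ud\pi_x=0$ for a.e.\ $x$. By Lemma \ref{lem:pair}, $\pi_x$ is a Dirac mass.
\end{proof}

Let $k_r$ be the radial function supported in $\overline B_r$ with
\begin{align*}
 \nabla k_r(z)=K_r(z):=\frac z{4\pi}\big(|z|^{-3}-r^{-3}\big)_+ .
\end{align*}
Then $\Delta(k_r*v)=v-\fint_{B_r}v(\cdot+h)\ud h$. Let $u,v\in L^2\cap L^\infty(M;\R^3)$, and suppose that $\dv u$ and $\curl v$ are finite measures. Using $\Delta=\nabla\dv-\curl\curl$, we obtain
\begin{align}\label{identity}
\begin{split}
 I_r(u,v)&:=\frac12\int_M\fint_{B_r}D_hu\cdot D_hv\ud h\ud x=\int_Mu\cdot\Delta(k_r*v)\ud x\\
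 &=-\int_M\dv(k_r*v)\ud(\dv u)-\int_M\curl(k_r*u)\cdot\mathrm d(\curl v).
\end{split}
\end{align}
This is justified by mollification, because $K_r\in L^1$ and so $K_r*u$ and $K_r*v$ are bounded and uniformly continuous.

\begin{lemma}\label{lem:besov}
Let $Q\in L^2(M;\cK)$, and suppose that $\dv\Phi(Q)$ is a finite measure for each $\Phi\in\mathcal E$. Let $\varphi\in C_c^\infty(M;[0,1])$ or $\varphi\equiv1$. Put $u^i=\varphi\Phi^i(Q)$, $v^i=\varphi V^i(Q)$ and $N(r)=\sup_{|h|\le r}\|D_h(\varphi Q)\|_{L^2}$. Then
\begin{align}\label{besov}
 N(r)^2\le C\sum_i\Big(\int|K_r*v^i|\ud|\dv u^i|+\int|K_r*u^i|\ud|\curl v^i|\Big)+C_\varphi r^2 .
\end{align}
In particular $[Q]<\infty$.
\end{lemma}

\begin{proof}
For bounded $f$ and $|h|\le r$ we have $D_h(\varphi f)=\varphi D_hf+O(r)$. The error is supported near $\operatorname{supp}\varphi$, and is absent if $\varphi\equiv1$. So Lemma \ref{lem:pair} and Young's inequality give
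\begin{align*}
 \fint_{B_r}\|D_h(\varphi Q)\|_{L^2}^2\ud h\le C\sum_iI_r(u^i,v^i)+C_\varphi r^2 .
\end{align*}
The left side is at least $cN(r)^2$: write $h=h'+(h-h')$ and average over $h'\in B_{r/2}(h/2)$. Now \eqref{besov} follows from \eqref{identity}. For the last assertion take $\varphi\equiv1$ and use $\|K_r\|_{L^1}\le r$.
\end{proof}

\subsection{Rigid fields}

Let $\cR$ be the family consisting of the constant $\cK$-valued fields and the hedgehogs $H_a$. It is compact in $L^2_{loc}(\R^3)$. Two distinct nonzero members of $\cR$ agree at most on a line.

Let $P,P'\in\cK$ have directors $n,n'$, where the director of $0$ is taken to be $0$. Then
\begin{align}\label{det}
 |\det(n,n',e)|\le|\bg_e(P)-\bg_e(P')| .
\end{align}
Indeed, the left side is zero if $e\times n$ or $e\times n'$ vanishes. Otherwise, if $\alpha$ is the angle between these two vectors, the left side is at most $|\sin\alpha|$ and the right side is $\sqrt2|\sin\alpha|$. Note that the left side is continuous on $\cK\times\cK$.

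\begin{lemma}\label{lem:rigid}
Let $U$ be open and convex, and let $P_j\to P$ in $L^1_{loc}(U;\cK)$ with $|P|$ constant. Suppose that $|\partial_e\bg_e(P_j)|(K)\to0$ for every compact $K\subset U$ and a dense set of $e\in\Sp$. Then $P$ agrees on $U$ with a member of $\cR$. In particular, this holds for any $P:U\to\cK$ such that $\dv\Phi(P)=0$ for all entropies.
\end{lemma}

\begin{proof}
We may assume that $P$ is $\cN$-valued. For the given directions, $D_{te}\bg_e(P_j)\to0$ in $L^1_{loc}(U\cap(U-te))$. By \eqref{det}, $\det(n(x),n(x+h),h)=0$ for a.e.\ $x$, for a dense set of $h$. By continuity of translations in $L^1$ this holds for every $h$. Hence
\begin{align*}
 \det(n(x),n(y),x-y)=0
\end{align*}
for a.e.\ $(x,y)$, and then for every pair of Lebesgue points of $P$. This says that the lines $\ell_x=x+\R n(x)$ meet pairwise in projective space. Take two distinct ones. They span a plane $\Pi$ and meet at a point $a$, possibly at infinity. If $x\notin\Pi$, then $\ell_x$ meets $\Pi$ in only one point and meets both lines, so it passes through $a$. Thus $P$ is constant or equal to $H_a$.

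For the last assertion take $P_j=P$, and use the constant entropies and Lemma \ref{lem:sing}.
\end{proof}

For measurable $Q:\R^3\to\cK$ define
\begin{align*}
 \omega_r(x)=\min_{Z\in\cQ}\Big(\fint_{B_r(x)}|Q-Z|^2\Big)^{1/2},\qquad
 d_r(x)=\min_{P\in\cR}\Big(\fint_{B_r(x)}|Q-P|^2\Big)^{1/2}.
\end{align*}
Let $\bar\omega$ and $\bar d$ be their upper limits as $r\to0$. Note that $\omega_r\le1$, and that $\bar\omega=0$ Lebesgue-a.e.

\begin{lemma}\label{lem:osc}
There is an absolute constant $C$ such that $\bar\omega\le C\bar d$ outside a countable set.
\end{lemma}

\begin{proof}
For $Q=H_a$ one has $\omega_r(x)=w(r/|x-a|)$. The function $w$ is continuous and positive on $(0,\infty]$, and $w(t)/t$ has a finite positive limit as $t\to0$. So there is $\eta_0>0$ such that $w(t)\le2\eta_0$ implies $w(t/2)\le\frac23w(t)$.

Let $\eta\le\eta_0/12$ be a small constant, fixed below. It suffices to consider points with $\bar d(x)<\eta$. For such a point, choose $k$ with $d_r(x)\le\eta$ for all $r<1/k$. If $\omega_r(x)\le\eta_0$ for one such $r$, comparison with the best member of $\cR$ gives
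\begin{align*}
 \omega_{r/2}\le\frac23(\omega_r+d_r)+\sqrt8\,d_r\le\frac23\omega_r+4d_r\le\eta_0 .
\end{align*}
Iterating, and using $\omega_{r'}\le\sqrt8\,\omega_r$ for $r/2\le r'\le r$, we get $\bar\omega(x)\le12\sqrt8\,\bar d(x)$.

Otherwise $x$ belongs to the set
\begin{align*}
 Z_k=\{d_r\le\eta\text{ and }\omega_r>\eta_0\text{ for all }r<1/k\}.
\end{align*}
Suppose that $x,y\in Z_k$ and $0<t=|x-y|<1/(2k)$. Let $P\in\cR$ realize $d_{2t}(x)$. If $P$ is a hedgehog, one of the two points, say $z$, is at distance at least $t/2$ from its center. If $P$ is constant take $z=x$. In either case, for $0<\theta<1$,
\begin{align*}
 \omega_{\theta t}(z)\le C\theta+(2/\theta)^{3/2}\eta .
\end{align*}
If we fix first $\theta$ and then $\eta$ small, this is less than $\eta_0$, a contradiction. So each $Z_k$ is countable.
\end{proof}

\section{Structure of the limit configurations}

In this section we fix $Q\in\cX$ and prove Theorem \ref{thm:2}. We write $Q^{x,r}(z)=Q(x+rz)$. For an entropy $\Phi$ put
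\begin{align*}
 m_\Phi=\dv\Phi(Q)-A_\Phi(Q):\cT(Q).
\end{align*}
The last term is integrable, because $A_\Phi(0)=0$ and $|\Omega|<\infty$.

\subsection{Concentration on a set of finite area}

\begin{proposition}\label{prop:S}
There is a Borel set $S\subset\{\bar\omega>0\}$ with $\cH(S)<\infty$ such that, for every entropy $\Phi$, $m_\Phi$ is a measure and
\begin{align}\label{mS}
 |m_\Phi|\le C\|\Phi\|_{L^\infty(\Sp)}\,\cH\res S .
\end{align}
The constant $C$ does not depend on $\Phi$.
\end{proposition}

\begin{proof}
\emph{Step 1.} Since $\int\omega_r^2\ud x\le[Q]^2r$, there are $r_j\to0$ such that $r_j^{-1}\omega_{r_j}^2\ud x$ converges weakly-$*$ to a finite measure $\lambda$. Let $Q_r$ be a standard mollification of $Q$ at scale $r$. Then $\dist(Q_r,\cK)+r|\nabla Q_r|\le C\omega_r$, and $\cT(Q_r)\to\cT(Q)$ in $L^2$. Applying \eqref{chain} to $Q_{r_j}$ and passing to the limit, we find
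\begin{align}\label{mlambda}
 |m_\Phi|\le C_\Phi\lambda\qquad\text{for every entropy }\Phi .
\end{align}

\emph{Step 2.} Let $\mu=\sum_{\Phi\in\mathcal E}|m_\Phi|$. We use Lemma \ref{lem:besov} with $\varphi\in C_c^\infty$. The kernel $K_r$ has mean zero, and $\|K_r\|_{L^{4/3}}=Cr^{1/4}$. The maps $\Phi^i,V^i$ are bounded and Lipschitz on $\cK$. Subtracting averages over $B_r(x)$ and using H\"older's inequality, we get
\begin{align*}
 |K_r*u^i|+|K_r*v^i|\le Cr\,\varphi\,\omega_r^{1/2}+C_\varphi r^2 .
\end{align*}
Also $\int\varphi^2\omega_r^2\ud x\le2N(r)^2+C_\varphi r^2$. The measures $|\dv u^i|$ and $|\curl v^i|$ are bounded by $\varphi\mu$ plus an integrable function. Divide \eqref{besov} by $r=r_j$ and apply Fatou's lemma. As $\bar\omega=0$ Lebesgue-a.e., the integrable function does not contribute, and
\begin{align*}
 \int\varphi^2\ud\lambda\le C\int\varphi^2\,\bar\omega^{1/2}\ud\mu .
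\end{align*}
Since $\varphi$ is arbitrary, this and \eqref{mlambda} give
\begin{align}\label{selfimprove}
 \lambda\le C\bar\omega^{1/2}\mu\le C\bar\omega^{1/2}\lambda .
\end{align}
Hence there is $\eta_*>0$ such that $\bar\omega\ge\eta_*$ holds $\lambda$-a.e. In particular $\lambda$ is singular, and $m_\Phi$ is the singular part of $\dv\Phi(Q)$.

If $u$ is a bounded field and $\dv u$ is a measure, then $|(\dv u)(B_r(x))|\le4\pi r^2\|u\|_{L^\infty}$ for every ball. By Besicovitch's differentiation theorem, the upper $2$-density of $|\dv u|$ is at most $4\|u\|_{L^\infty}$ at $|\dv u|$-a.e.\ point. So $|\dv u|\le C\|u\|_{L^\infty}\cH$ by \cite[Theorem 2.56]{AFP}. Consequently
\begin{align}\label{mH}
 |m_\Phi|\le C\|\Phi\|_{L^\infty(\Sp)}\cH,
\end{align}
and \eqref{selfimprove} shows that $\lambda\ll\cH$.

\emph{Step 3.} For every $\eta>0$ there is $\eta_1>0$ such that
\begin{align}\label{small}
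 \lambda(B_r(x))+\int_{B_r(x)}|\cT(Q)|\le2\eta_1r^2\quad\Longrightarrow\quad d_r(x)\le\eta .
\end{align}
Otherwise, by \eqref{mlambda}, there are rescalings $P_j=Q^{x_j,r_j}$ with $d_{r_j}(x_j)>\eta$ and $|\dv\Phi(P_j)|(B_1)\to0$ for every entropy. They are bounded, so by Lemma \ref{lem:compact} a subsequence converges in $L^2(B_1)$. The limit is in $\cR$ by Lemma \ref{lem:rigid}, a contradiction.

Choose $\eta$ with $C\eta<\eta_*$, where $C$ is the constant of Lemma \ref{lem:osc}, and set
\begin{align*}
 S_0=\Big\{x:\ \limsup_{r\to0}r^{-2}\lambda(B_r(x))\ge\eta_1\Big\},\qquad S=S_0\cap\{\bar\omega>0\}.
\end{align*}
Then $\cH(S_0)\le C\lambda(M)/\eta_1$. We recall that every $f\in L^1_{loc}$ satisfies
\begin{align}\label{L1density}
 r^{-2}\int_{B_r(x)}|f|\to0\qquad\text{for }\cH\text{-a.e.\ }x .
\end{align}
By \eqref{small} and Lemma \ref{lem:osc}, $\bar\omega<\eta_*$ at $\cH$-a.e.\ point outside $S_0$. By Step 2, $\lambda$ is concentrated on $S$. Now \eqref{mS} follows from \eqref{mlambda} and \eqref{mH}.
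\end{proof}

\subsection{Rectifiability and the anchoring condition}

Split $S$ into a countably $\cH$-rectifiable part $S'$ and a purely unrectifiable part $S''$. Let $\Sigma=S'\cup\partial^*\Omega$, which is rectifiable and has finite area. Since \eqref{mS} involves no derivative of $\Phi$, it passes to the singular entropies.

\begin{lemma}\label{lem:slice}
For a.e.\ $e\in\Sp$ there is $f_e\in L^1(M)$ such that $\partial_e\bg_e(Q)$ is a measure and
\begin{align}\label{slice}
 |\partial_e\bg_e(Q)|\le C\big(f_e\ud x+\cH\res\Sigma\big).
\end{align}
For each entry $g$ of $\bg_e$, the absolutely continuous part of $\partial_e[g(Q)]$ equals $A_{ge}(Q):\cT(Q)$ on $\Omega\cap\{n\ne\pm e\}$, where $A_{ge}$ is defined by \eqref{defA}.
\end{lemma}

\begin{proof}
Let $f_e=|\cT(Q)|/|e\times n|$ on $\Omega\cap\{n\ne\pm e\}$, and $f_e=0$ elsewhere. Since $|e\times n|^{-1}$ is integrable in $e\in\Sp$, Fubini's theorem gives $f_e\in L^1$ for a.e.\ $e$. For such $e$, use the entropies of Lemma \ref{lem:sing}. The functions $A_{\Psi^\tau}(Q):\cT(Q)$ are bounded by $Cf_e$ and converge pointwise, and $|m_{\Psi^\tau}|\le C\cH\res S$. Letting $\tau\to0$ proves the lemma with $S$ in place of $\Sigma$.

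The Besicovitch-Federer theorem \cite[Theorem 18.1]{Mat} states that a purely unrectifiable Borel set of finite $\cH$ measure projects onto a null set of $e^\perp$ for a.e.\ $e$. On the other hand, if $\partial_eu$ is a measure, then $|\partial_eu|$ is the integral over $e^\perp$ of the variations of $u$ along the lines parallel to $e$; see \cite[Section 3.11]{AFP}. So $|\partial_eu|$ vanishes on Borel sets with null projection. Hence $|\partial_e\bg_e(Q)|(S'')=0$ for a.e.\ $e$.
\end{proof}

\begin{proposition}\label{prop:anchor}
Theorem \ref{thm:2}(i) holds, and $\cH(S\setminus\partial^*\Omega)=0$.
\end{proposition}

\begin{proof}
Fix a countable dense set of directions for which Lemma \ref{lem:slice} holds. At $\cH$-a.e.\ $x\in M$ the following are true:
\begin{itemize}
\item \eqref{L1density} holds for $\cT(Q)$ and for all these $f_e$;
\item $r^{-2}\cH(S\cap B_r(x))$ is bounded;
\item there is a plane $\Pi=\xi^\perp$, $|\xi|=1$, with $r^{-2}\cH(\Sigma\cap(x+rK))\to0$ for every compact $K$ disjoint from $\Pi$;
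\item either $x\in\partial^*\Omega$, or $\Omega$ has density $0$ or $1$ at $x$.
\end{itemize}
For the third property, take the approximate tangent plane if $x\in\Sigma$, and any plane otherwise.

At such a point, \eqref{mS} and Lemma \ref{lem:compact} show that $Q^{x,r}$ is precompact in $L^2_{loc}$ as $r\to0$. Let $P$ be a limit. Then $\cT(P)=0$. Since $\partial^*\Omega\subset\Sigma$, $|P|$ is constant on each side of $\Pi$. By \eqref{slice} and Lemma \ref{lem:rigid}, $P$ agrees on the two sides with fields $P^\pm\in\cR$. Then $\cT(P)=0$ and \eqref{jump} give
\begin{align}\label{RH}
 P^+-P^-\in\R\Big(\xi\otimes\xi-\frac13I\Big)\quad\text{a.e.\ on }\Pi .
\end{align}

Suppose that $x\notin\partial^*\Omega$. Then $P^\pm$ are both zero or both $\cN$-valued. In the second case $P^+-P^-=n^+\otimes n^+-n^-\otimes n^-$ is a singular matrix, whereas $\xi\otimes\xi-\frac13I$ is invertible. So $P^+=P^-$ on $\Pi$, and therefore everywhere. In both cases $P\in\cR$. As $P$ was an arbitrary limit, $\bar d(x)=0$. By Lemma \ref{lem:osc}, $\bar\omega=0$ at $\cH$-a.e.\ point outside $\partial^*\Omega$. This gives $\cH(S\setminus\partial^*\Omega)=0$.

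Suppose that $x\in\partial^*\Omega$. Then $\{P\ne0\}=\{z\cdot\nu(x)>0\}$, so we may take $\xi=\nu(x)$ and $P^-=0$. By \eqref{RH}, $P^+=\xi\otimes\xi-\frac13I$ on $\Pi$, and therefore everywhere.
\end{proof}

In particular, if $\cT(Q)=0$ in an open convex set contained in $\Omega$ up to a null set, then all entropy productions vanish there. By Lemma \ref{lem:rigid}, $Q$ is constant or a hedgehog in that set.

\subsection{Absence of walls}

\begin{proof}[Proof of Theorem \ref{thm:2}(ii)]
By Propositions \ref{prop:S} and \ref{prop:anchor}, $m_\Phi$ has a bounded density with respect to $\cH\res\partial^*\Omega$. Blowing up at Lebesgue points of this density and using Theorem \ref{thm:2}(i), we see that it equals $\nu\cdot\Phi(\nu)$. So the singular parts of $\dv\Phi^i(Q)$ and $\curl V^i(Q)$ have densities $\nu\cdot\Phi^i(\nu)$ and $\nu\times V^i(\nu)$.

Let $f$ be a component of $\Phi^i$ or $V^i$. The functions
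\begin{align*}
 \frac1r\big(K_r*f(Q)\big)(x)=\int K_1(z)f(Q(x-rz))\ud z
\end{align*}
are uniformly bounded. As $r\to0$ they tend to $0$ Lebesgue-a.e. At $\cH$-a.e.\ point of $\partial^*\Omega$ they tend to
\begin{align*}
 f(\nu)\int_{\{z\cdot\nu<0\}}K_1(z)\ud z=-\frac3{16}f(\nu)\,\nu .
\end{align*}
By \eqref{identity}, dominated convergence and Lemma \ref{lem:pair},
\begin{align*}
 \lim_{r\to0}\frac1r\sum_iI_r\big(\Phi^i(Q),V^i(Q)\big)
 &=\frac3{16}\int_{\partial^*\Omega}\sum_i\Big[(\nu\cdot\Phi^i)(\nu\cdot V^i)+(\nu\times\Phi^i)\cdot(\nu\times V^i)\Big]\ud\cH\\
 &=36\cdot\frac3{16}\,\cH(\partial^*\Omega),
\end{align*}
where $\Phi^i$ and $V^i$ are evaluated at $\nu$. The same computation with $u=v=\chi e_1$ gives
\begin{align*}
 \lim_{r\to0}\frac1rI_r(\chi e_1,\chi e_1)=\frac3{16}\,\cH(\partial^*\Omega).
\end{align*}
By Lemma \ref{lem:pair} again,
\begin{align*}
 \Lambda(Q(x),Q(y))-36|\chi(x)-\chi(y)|^2\ge30\,\chi(x)\chi(y)|Q(x)-Q(y)|^2 .
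\end{align*}
Subtracting $36$ times the second limit from the first proves the claim.
\end{proof}

\subsection{Identification of the elastic energy}

\begin{proof}[End of the proof of Theorem \ref{thm:2}]
We show in the Appendix that $Q$ has an approximate differential $\nabla Q$ a.e. In view of \eqref{TOF}, the formula for $\cF_0$ follows once we prove that $\cT(Q)=\cT[\nabla Q]$ a.e.

At a.e.\ $x\notin\Omega$, the set $\Omega$ has density zero and its perimeter in $B_r(x)$ is $o(r^3)$. The relative isoperimetric inequality gives $|\Omega\cap B_r(x)|=o(r^{9/2})$. So the mollifications of $Q$ satisfy $|\cT(Q_r)(x)|\le Cr^{-4}|\Omega\cap B_r(x)|\to0$. Hence $\cT(Q)=0$ a.e.\ outside $\Omega$.

At a.e.\ $x\in\Omega$, $\nabla Q$ is tangent. We may write $\cT(Q)-\cT[\nabla Q]=\cT[G]$ with $G$ tangent, given by vectors $p_k$. Put $p(e)=\sum_k(e\cdot e_k)p_k$. By slicing, the absolutely continuous part of $\partial_e\bg_e(Q)$ is the approximate derivative of $\bg_e(Q)$ in the direction $e$. Comparing with Lemma \ref{lem:slice} and \eqref{defA}, we get $(p(e)\cdot\nabla)\bg_e(n)=0$ whenever $n\ne\pm e$. That is,
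\begin{align*}
 \det(e,p(e),n)=0 .
\end{align*}
At a.e.\ $x$ this holds for a countable dense set of $e$, and so for all $e$. In coordinates where $n=e_3$, it means that $p_{11}=p_{22}$, $p_{12}=p_{21}=0$ and $p_3=0$. By \eqref{Ttan}, $\cT[G]=0$.

Next let $U$ be open with $|U\setminus\Omega|=0$, and let $\varphi\in C_c^\infty(U;[0,1])$. By Proposition \ref{prop:anchor}, $m_\Phi=0$ in $U$. So in Lemma \ref{lem:besov}, $\dv u^i$ and $\curl v^i$ belong to $L^2$. Since $K_r$ has mean zero,
\begin{align*}
 \|K_r*u^i\|_{L^2}+\|K_r*v^i\|_{L^2}\le CrN(r)+C_\varphi r^2 .
\end{align*}
Then \eqref{besov} gives $N(r)=O(r)$, that is, $\varphi Q\in H^1$.

Finally let $\Omega$ be bounded, open and smooth. If $Q\in H^1(\Omega;\cN)$ and $n=\pm\nu$ on $\partial\Omega$, the extension of $Q$ by zero is in $BV\cap L^\infty$, and $\cT(Q)\in L^2$ by \eqref{jump}. So $Q\in\cX$. Conversely, let $Q\in\cX$ and $d=\dist(\cdot,\Omega)$. Let $Q'=\nabla d\otimes\nabla d-\frac13I$ in a thin collar $\{0<d<d_0\}$, and $Q'=0$ elsewhere. We have just seen that $Q'\in\cX$, so $Q+Q'\in\cX$. Hence $Q+Q'\in H^1_{loc}(\{d<d_0\})$. This gives $Q\in H^1(\Omega)$ with the required trace.
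\end{proof}

\section{Asymptotics of the energy}

In Sections 4.1 and 4.2 we assume that $\gamma_\ve\to\gamma\in(0,\infty)$. Then $\delta\to0$ and $-L_2/12\to L_1/8$ in \eqref{split}.

\subsection{Compactness and lower bound estimate}

\begin{proof}[Proof of Theorem \ref{thm:1}(i) and (ii)]
Let $\cF_\ve(Q_\ve)$ be bounded. By \eqref{split} and \eqref{Fdist},
\begin{gather*}
 \|\cT(Q_\ve)\|_{L^2}\le C,\qquad\|\dist(Q_\ve,\cK)\|_{L^2}\le C\ve,\\
 \int_M\dist(Q_\ve,\cK)|\nabla Q_\ve|\ud x\le C .
\end{gather*}
As in \cite{Mod}, set
\begin{align*}
 \psi_\ve=\frac23\int_0^{s_\ve}t(1-t)\ud t,\qquad s_\ve=\min\big\{1,\sqrt{3/2}\,|Q_\ve|\big\}.
\end{align*}
By \eqref{Fpolar},
\begin{align}\label{MM}
 |\nabla\psi_\ve|\le\sqrt{2F_b(Q_\ve)}\,|\nabla Q_\ve|\le\frac\delta2|\nabla Q_\ve|^2+\frac1\delta F_b(Q_\ve).
\end{align}
The sets $\{|Q_\ve|>\frac12\}$ have bounded measure; on $\R^3$ this follows from the Sobolev inequality for $\psi_\ve\in W^{1,1}$. So Lemma \ref{lem:chain} shows that $\dv\Phi(Q_\ve)$ is bounded in $L^1(M)$ for every entropy.

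By Lemma \ref{lem:compact}, a subsequence converges in $L^2_{loc}$ to a $\cK$-valued field $Q$ with $|\Omega|<\infty$. Moreover $\cT(Q_\ve)\rightharpoonup\cT(Q)$ in $L^2$, and each $\dv\Phi(Q)$ is a finite measure. Lemma \ref{lem:besov} gives $Q\in\cX$, which proves (i).

Since $\psi_\ve\to\frac19\chi$ in $L^1_{loc}$, (ii) follows from \eqref{split}, \eqref{MM} and the lower semicontinuity of the total variation and of the $L^2$ norm.
\end{proof}

\subsection{Upper bound estimate}

\begin{proof}[Proof of Theorem \ref{thm:1}(iii)]
\emph{Step 1: the kernel.} Let $s\in C^\infty(\R)$ go from $0$ to $1$, with $s'$ even, supported in some $[-R,R]$, and nonincreasing on $(0,\infty)$. Put
\begin{align*}
 E(s)=\int_\R\Big\{\frac13(s')^2+\mathfrak f(s)\Big\}\ud t .
\end{align*}
The profile $(1+e^{-t})^{-1}$ has energy $\frac19$. Cutting off and renormalizing its derivative, we can make $E(s)$ arbitrarily close to $\frac19$. The radial kernel
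\begin{align*}
 \rho(z)=-\frac{s''(|z|)}{2\pi|z|}
\end{align*}
is smooth, nonnegative and supported in $\overline B_R$. Its integral over the plane $\{z_3=t\}$ is $s'(t)$. So it has unit mass, and its convolution with the indicator of $\{z\cdot\nu>0\}$ is $s(z\cdot\nu)$.

Let $\rho_\delta=\delta^{-3}\rho(\cdot/\delta)$, $Q^\delta=\rho_\delta*Q$ and $\chi^\delta=\rho_\delta*\chi$. Then $Q^\delta\to Q$ and $\cT(Q^\delta)\to\cT(Q)$ in $L^2$. By \eqref{split} and a diagonal argument, it suffices to prove that
\begin{align}\label{goal}
 \lim_{\delta\to0}\int_M\Big\{\frac\delta2|\nabla Q^\delta|^2+\frac1\delta F_b(Q^\delta)\Big\}\ud x=E(s)\,\cH(\partial^*\Omega).
\end{align}
Constants may now depend on $\rho$.

\emph{Step 2: reduction to $\chi$.} For $x\in M$ and $U=B_{R\delta}(x)$, put
\begin{align*}
 w_\delta(x)^2=\fint_U\fint_U\chi(y)\chi(z)|Q(y)-Q(z)|^2\ud y\ud z .
\end{align*}
By Theorem \ref{thm:2}(ii), $\int w_\delta^2\ud x=o(\delta)$. If $|U\cap\Omega|>0$, we can choose $z\in U\cap\Omega$ so that $P=Q(z)\in\cN$ satisfies
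\begin{align*}
 \Big(\fint_U|Q-\chi P|\Big)^2\le\fint_U\chi\ \fint_U\chi|Q-P|^2\le w_\delta(x)^2 .
\end{align*}
If $|U\cap\Omega|=0$, any $P\in\cN$ will do. At the point $x$ we then have
\begin{align*}
 |Q^\delta-\chi^\delta P|+\delta|\nabla Q^\delta-P\otimes\nabla\chi^\delta|\le Cw_\delta .
\end{align*}
Since $\sqrt{F_b}$ is locally Lipschitz and $F_b(tP)=\mathfrak f(t)$, this yields
\begin{align*}
 \Big|\sqrt{F_b(Q^\delta)}-\sqrt{\mathfrak f(\chi^\delta)}\Big|+\delta\Big||\nabla Q^\delta|-\sqrt{2/3}\,|\nabla\chi^\delta|\Big|\le Cw_\delta .
\end{align*}
By the triangle inequality in $L^2$, \eqref{goal} follows from
\begin{align}\label{scalar}
 \lim_{\delta\to0}\int_M\Big\{\frac\delta3|\nabla\chi^\delta|^2+\frac1\delta\mathfrak f(\chi^\delta)\Big\}\ud x=E(s)\,\cH(\partial^*\Omega).
\end{align}

\emph{Step 3: proof of \eqref{scalar}.} For $y\in\partial^*\Omega$, the functions $z\mapsto\chi^\delta(y+\delta z)$ converge in $C^1_{loc}$ to $s(z\cdot\nu(y))$, with uniform bounds. By dominated convergence,
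\begin{align*}
 \delta\int_M|\nabla\chi^\delta|^2\ud x
 &=\int_{\partial^*\Omega}\int\rho(z)\,\delta\nabla\chi^\delta(y+\delta z)\cdot\nu(y)\ud z\ud\cH(y)\\
 &\to\cH(\partial^*\Omega)\int_\R(s')^2\ud t .
\end{align*}
In the same way,
\begin{align*}
 \frac{\mathrm d}{\mathrm d\delta}\int_M\mathfrak f(\chi^\delta)\ud x
 &=-\int_{\partial^*\Omega}\int\rho(z)\,\mathfrak f'(\chi^\delta(y+\delta z))\,z\cdot\nu(y)\ud z\ud\cH(y)\\
 &\to-\cH(\partial^*\Omega)\int_\R t\,\mathfrak f'(s)s'\ud t=\cH(\partial^*\Omega)\int_\R\mathfrak f(s)\ud t .
\end{align*}
As $\int\mathfrak f(\chi^\delta)\ud x\to0$, the quotient $\delta^{-1}\int\mathfrak f(\chi^\delta)\ud x$ has the same limit. This proves \eqref{scalar}.
\end{proof}

\begin{remark}
The recovery sequence is bounded and $\cT(Q^\delta)$ converges strongly. So the proof is unchanged if the last term of \eqref{split} is replaced by $\int\mathbb A(Q)\cT(Q):\cT(Q)$, with $\mathbb A$ continuous and uniformly positive definite. Weighting separately the first two terms, the third term and the last term of \eqref{Ttan}, one obtains \eqref{droplet} for any $k_2>k_1>0$ and $k_3>0$, with $k_2+k_4=2k_1$.
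\end{remark}

\subsection{Minimizers and the other scalings}

\begin{proof}[Proof of Corollary \ref{cor}]
For small $\ve$, minimizers $Q_\ve$ exist by the direct method. Let $Q\in\cX$ have $|\Omega|=m$; a horizontal slab with $n=e_3$ is an example. For the fields $Q^\delta$ of Section 4.2,
\begin{align*}
 0\le\|Q\|_{L^2}^2-\|Q^\delta\|_{L^2}^2=\frac12\int(\rho_\delta*\rho_\delta)(h)\,\|D_hQ\|_{L^2}^2\ud h\le R[Q]^2\delta .
\end{align*}
So a multiple $(1+O(\delta))Q^\delta$ satisfies the constraint. This changes $\sqrt{F_b}$ by $O(\delta)$ and does not affect \eqref{goal}. Hence Theorem \ref{thm:1}(iii) holds with the constraint.

Under the constraint, $|\mathcal G|\le\frac12\cF_\ve+C$, so $\cF_\ve(Q_\ve)$ is bounded. The functional $\mathcal G$ is continuous when $Q_\ve$ converges strongly and $\cT(Q_\ve)$ weakly in $L^2$. The conclusions now follow from Theorem \ref{thm:1}.
\end{proof}

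\begin{remark}
In this regime the director does change the shape of the drop. Let $m$ be so small that the isoperimetric sets in $\mathbb T^3$ are balls \cite{MJ}, and let $q=0$. If $B=0$, a minimizer of the limit problem must be a ball with $\cT(Q)=0$. By Section 3.2 it carries the centered hedgehog. If $B=b\,e_3\otimes e_3$, comparison with a slab gives
\begin{align*}
 \cF_0(Q)+b\int_\Omega(1-n_3^2)\ud x\le\frac{2\gamma}9 .
\end{align*}
As $b\to\infty$, minimizers converge along subsequences to a field $\chi(e_3\otimes e_3-\frac13I)\in\cX$ with perimeter at most $2$. The anchoring condition forces $\nu=\pm e_3$, so the limit is a slab.
\end{remark}

\begin{proof}[Proof of Proposition \ref{prop:other}]
Use \eqref{split} if $L_2\le0$, and drop the divergence term in \eqref{LdG} if $L_2>0$. With the first inequality of \eqref{MM} we get
\begin{align*}
 \cF_\ve(Q_\ve)\ge\min\big\{\gamma_\ve,\sqrt{L_1}/\ve\big\}\int_M|\nabla\psi_\ve|\ud x .
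\end{align*}
If $\gamma_\ve\to\infty$, a subsequence of $\psi_\ve$ therefore tends to a constant. Together with \eqref{Fdist}, this gives the first assertion.

Let $\gamma_\ve\to0$. By \eqref{jump}, every field $Q=s(|x|)H_0$ with $s$ Lipschitz has $\cT(Q)=0$. Let $s$ vanish outside $[\frac18,\frac14]$ and alternate between $0$ and $1$ on $k$ equal subintervals, with linear transitions of width $w=\ve^2(\gamma_\ve+\ve)$. By \eqref{decomp},
\begin{align*}
 \cF_\ve(Q)\le C\beta_\ve^2+Ck\Big(\frac{\beta_\ve^2}w+\frac w{\ve^2}\Big)\le Ck(\gamma_\ve+\ve).
\end{align*}
If $k\to\infty$ slowly, the energy tends to zero. The weak limit is $\frac12H_0$ in the shell. It is not $\cK$-valued, so no subsequence converges strongly.
\end{proof}

\section{Appendix}

We prove that every $Q\in\cX$ is approximately differentiable a.e., using only Lemma \ref{lem:slice}. It suffices to consider points of $\Omega$. Put
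\begin{align*}
 J(x,y)=\det(n(x),n(y),x-y).
\end{align*}
Let $\theta>0$ be a small absolute constant, fixed in Step 2, and let $\eta=\theta^3/40$.

\emph{Step 1: good sets.} For a.e.\ $e$, the function $\bg_e(Q)$ is locally $BV$ on a.e.\ line parallel to $e$. Such functions are differentiable a.e. By \eqref{det} and Fubini's theorem,
\begin{align*}
 \operatorname*{ess\,sup}_{0<t<1}\ t^{-2}|J(x,x+te)|<\infty\qquad\text{for a.e.\ }(x,e)\in\Omega\times\Sp .
\end{align*}
Let $E_k$ be the set of $x\in\Omega$ for which this quantity exceeds $k$ for at most a fraction $\eta$ of the directions. The sets $E_k$ exhaust $\Omega$ up to a null set, and
\begin{align}\label{good}
 \big|\{z\in B_r(x):|J(x,z)|>kr^2\}\big|\le\eta|B_r|\qquad(x\in E_k,\ r<1).
\end{align}
By the theorems of Lebesgue and Egorov, almost all of $E_k$ is covered by countably many compact sets $E\subset E_k$ of diameter less than $\frac12$ with the following property. For $x\in E$ and $r\le\operatorname{diam}E$, the set
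\begin{align*}
 G_x=\{z\in E_k:\ |Q(z)-Q(x)|\le\theta\}
\end{align*}
fills $B_r(x)$ up to a fraction $\eta$.

\emph{Step 2: a two-point inequality.} We claim that
\begin{align}\label{twopoint}
 |J(x,y)|\le Ck|x-y|^2\qquad\text{for all }x,y\in E .
\end{align}
Let $r=|x-y|$, and choose coordinates with $x=0$ and $n(x)=e_3$. Put $a_1=0$, $a_2=\frac12e_1$ and $a_3=\frac12e_2$. Choose successively $z_i\in G_x\cap B_{\theta r}(ra_i)$, $i=1,2,3$, such that
\begin{align*}
 |J(z,z_i)|\le4kr^2\qquad\text{for }z\in\{x,y,z_1,\dots,z_{i-1}\}.
\end{align*}
This is possible by \eqref{good}, since at each step the excluded set has measure at most $\eta|B_r|+4\eta|B_{2r}|<|B_{\theta r}|$. Orient $n(z_i)$ so that it is close to $e_3$.

On $\R^3\times\R^3$ consider the nondegenerate form $\langle(u,v),(u',v')\rangle=u\cdot v'+u'\cdot v$. The Pl\"ucker vectors $\ell(z)=(n(z),r^{-1}z\times n(z))$ satisfy
\begin{align*}
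 \langle\ell(z),\ell(z')\rangle=r^{-1}J(z,z').
\end{align*}
The vector $\ell(z_i)$ is within $C\theta$ of $\ell_i=(e_3,a_i\times e_3)$. The $\ell_i$ are linearly independent, and $\langle\ell_i,\ell_j\rangle=0$ for all $i,j$. Fix $\ell_j^*$ with $\langle\ell_i,\ell_j^*\rangle=\delta_{ij}$. Then the six vectors $\ell_i,\ell_j^*$ form a basis. For $\theta$ small we can therefore write
\begin{align*}
 \ell(x)=\sum_i\big(b_i\,\ell(z_i)+c_i\,\ell_i^*\big),\qquad|b_i|\le C .
\end{align*}
Pairing with $\ell(z_j)$ gives $|c_i|\le Ckr$, because the matrix $\langle\ell_i^*,\ell(z_j)\rangle$ is close to the identity. Pairing with $\ell(y)$ then gives $|\langle\ell(x),\ell(y)\rangle|\le Ckr$, which is \eqref{twopoint}.

\emph{Step 3: conclusion.} After splitting $E$ into finitely many measurable pieces and rotating the coordinates for each, we may assume that $|n_1|,|n_2|,|n_3|\ge\frac12$ on $E$. Let $v=(-n_2,n_1)/n_3$. For $x,y\in E$ with $x_3=y_3$, write $x',y'$ for their first two coordinates. Then
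\begin{align*}
 |(v(x)-v(y))\cdot(x'-y')|=\frac{|J(x,y)|}{|n_3(x)n_3(y)|}\le Ck|x'-y'|^2 .
\end{align*}
So $v+Ckx'$ is monotone on each horizontal section of $E$. A monotone map has a maximal monotone extension, and this is differentiable at a.e.\ point of its domain \cite[Theorem 3.2]{AA}. Since $Q$ is a smooth function of $v$, it has approximate partial derivatives in $x_1$ and $x_2$ a.e.\ on $E$. Permuting the coordinates gives the same for $x_3$. A measurable function that has all its approximate partial derivatives a.e.\ on a set is approximately differentiable a.e.\ on that set \cite[3.1.4]{Fed}. This completes the proof.

\end{document}
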